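# The local–global principle for integral Kleinian sphere packings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every integral Kleinian sphere packing of dimension $n\ge4$, every sufficiently large integer that passes the congruence obstructions is a bend. The same holds for $n=3$ if one sphere has a congruence stabilizer or if there is a cusp of full rank. The statement is known to be false for $n=2$. For $n\ge7$ we also prove an asymptotic formula for the number of spheres with a given bend.

## 1. Introduction

Following Kapovich and Kontorovich [KK], a *Kleinian packing* is an infinite family $\mathscr P$ of round balls in $S^n=\mathbb R^n\cup\{\infty\}$, $n\ge 2$, whose interiors are the components of the domain of discontinuity of a geometrically finite group $\Gamma<\mathrm{Isom}(\mathbb H^{n+1})$. This class contains the crystallographic packings of [KN]. The *bend* of a ball is its signed inverse radius, and $\mathscr P$ is *integral* if all bends are integers. By [KK], integral Kleinian packings exist in abundance in every dimension.

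The central arithmetic question is which integers are bends. Call $N$ *admissible* if, for every $q$, it is congruent modulo $q$ to a bend. The *local–global principle* asserts that every sufficiently large admissible integer is a bend.

**Previous results.**

- For $n=2$, the principle was conjectured for Apollonian packings in [GLMWY, FS]. Bourgain and Kontorovich [BK2] proved it outside a set of density zero. Fuchs, Stange and Zhang [FSZ] extended this under tangency and congruence hypotheses. Haag, Kertzer, Rickards and Stange [HKRS] showed that the full principle is false.
- For $n=3$, Kontorovich [Ko] proved the principle for Soddy packings. Dias [Di] and Nakamura [Na] applied his method to orthoplicial packings. The method needs tangent spheres and a congruence subgroup of a Bianchi group. Jones [J, §7] surveys this work and conjectures the principle for a class of Kleinian sphere packings.
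- The number of spheres of bend *at most* $T$ in a bounded packing is asymptotic to $cT^\delta$, where $\delta$ is the Hausdorff dimension of the limit set $\Lambda$ [OS, PP].

I know of no earlier proof of the principle for a packing with $n\ge4$, and of no packing with a known asymptotic formula for the multiplicity of an individual bend.

**Theorem A.** *Let $\mathscr P$ be an integral Kleinian packing of $S^n$ with group $\Gamma$. Assume one of the following:*

1. *$n\ge4$;*
2. *$n=3$ and $\Gamma$ has a cusp of rank $3$;*
3. *$n=3$ and the stabilizer in $\Gamma$ of some sphere of $\mathscr P$ is a congruence group.*

*Then the admissible integers form a finite union of residue classes, and every sufficiently large admissible integer is a bend.*

Sphere stabilizers are always arithmetic lattices, and "congruence" has its usual meaning, recalled in §2. No tangency, superintegrality or transitivity is assumed. Case 3 includes the Soddy and orthoplicial packings, and it allows cocompact stabilizers.

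Call $\mathscr P$ *bounded* if one ball contains $\infty$ in its interior. Let $\operatorname{mult}(N)$ be the number of spheres of bend $N$.

**Theorem B.** *Let $\mathscr P$ be a bounded integral Kleinian packing with $\delta>(n+5)/2$. This inequality always holds if $n\ge7$. Then*
$$\operatorname{mult}(N)=\big(\mathfrak S(N)+o(1)\big)N^{\delta-1}\qquad(N\to\infty),$$
*where*
$$\mathfrak S(N)=\delta\lim_{k\to\infty}k!\,\lim_{T\to\infty}T^{-\delta}\,\#\{\text{spheres whose bend is}\le T\text{ and}\equiv N\bmod k!\}.$$
*On the admissible integers, $\mathfrak S$ lies between two positive constants.*

The proofs are not effective. The case $n=3$ with neither hypothesis 2 nor hypothesis 3 remains open.

**Method.** The idea of extracting quadratic polynomials from subgroups of $\Gamma$ is due to Sarnak [Sa]. The obstacle in general is that sphere stabilizers need not be congruence groups. For $n\ge4$ we avoid it by using their unipotent subgroups, which exist by Meyer's theorem even when no spheres touch. In case 3 we reduce the problem to the joint distribution of a torus orbit in two different quaternion algebras, and apply measure rigidity. In both arguments, compactness of $\widehat{\mathbb Z}$ lets us tailor the family of spheres to a hypothetical sequence of exceptions.

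Theorem B uses bilinear forms in the circle method, following [BK1], with a scale adapted to the modulus as in [FK]. Our bound for the full exponential sum loses no unbounded factor in $N$, so no uniform spectral gap is needed.

## 2. The arithmetic of a packing

Put $d=n+2$. On $V_{\mathbb R}=\mathbb R\times\mathbb R^n\times\mathbb R$ let $Q(a,u,c)=|u|^2-ac$, with bilinear form satisfying $\langle x,x\rangle=Q(x)$. We identify the ball of centre $\xi_0$ and signed radius $r$ with the unit vector $v=(1,\xi_0,|\xi_0|^2-r^2)/r$; half-spaces are limits of these. The bend is $\langle b,v\rangle$, where $b=(0,0,-2)$ is null.

Distinct $v,v'\in\mathscr P$ are linearly independent and satisfy $\langle v,v'\rangle\le-1$. At most one bend is negative.

The point $(\xi,h)$ of the upper half-space $\mathbb H=\mathbb H^{n+1}$ is the vector $z=(1,\xi,|\xi|^2+h^2)/h$. Thus
$$\langle b,z\rangle=\frac1h,\qquad -\langle v,z\rangle=\frac{|\xi-\xi_0|^2+h^2-r^2}{2rh}.\tag{1}$$
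Let $\Pi_v=\mathbb H\cap v^\perp$.

Part (c) of the next lemma is the subarithmeticity theorem of [KK].

**Lemma 2.1.**

(a) *$\Gamma$ has finitely many orbits on $\mathscr P$, and each stabilizer $\Gamma_w$, $w\in\mathscr P$, is a lattice in $O(w^\perp)$.*

(b) *The Zariski closure of $\Gamma$ contains $SO(Q)$.*

(c) *There is a $\Gamma$-invariant lattice $L\supset\mathscr P$ on which $Q$ is rational, and $b$ lies in the dual lattice $L^*$.*

*Proof.* (a) The outer $\varepsilon$-collars of the orbifolds $\Gamma_w\backslash\Pi_w$, one for each orbit, embed disjointly in the $\varepsilon$-neighbourhood of the convex core. That neighbourhood has finite volume, and volumes of hyperbolic $n$-orbifolds are bounded below.

(b) By Borel density the closure contains $SO(w^\perp)$ for every $w\in\mathscr P$. These are distinct maximal connected subgroups of $SO(Q)$.

(c) Put $L=\{x:\langle\gamma b,x\rangle\in\mathbb Z\text{ for all }\gamma\in\Gamma\}$. By (b), both $\Gamma b$ and $\mathscr P\subset L$ span $V_{\mathbb R}$, so $L$ is a lattice. The $\Gamma$-invariant quadratic forms make up a line that is rational with respect to $L$. Since $Q=1$ on $\mathscr P$, the form $Q$ is rational. ∎

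Let $V=L\otimes\mathbb Q$. By (a), $\Gamma_w$ has finite index in the stabilizer of $w$ in $O(L)$. It is a *congruence group* if it contains the image of a congruence subgroup of $\mathrm{Spin}(w^\perp)(\mathbb Q)$.

**A reduction.** The group $\Gamma$ is finitely generated, so the image of its preimage $\widetilde\Gamma\subset\mathrm{Spin}(V)(\mathbb Q)$ has finite index in $\Gamma$. By strong approximation for Zariski-dense subgroups [MVW, We], the closure of $\widetilde\Gamma$ in $\mathrm{Spin}(V)(\mathbb A_f)$ is open. Intersect $\widetilde\Gamma$ with a small compact open product subgroup, and replace $\Gamma$ by the image. This preserves the hypotheses of both theorems.

We may therefore assume that **$\Gamma$ is torsion-free and is a dense subgroup of $\prod_p\mathcal K_p$, where $\mathcal K_p\subset SO(V_p)$ is compact and open.** Fix a finite set of primes $\Sigma_0\ni2$ such that, for $p\notin\Sigma_0$, the lattice $L_p$ is unimodular, $b$ is primitive in $L_p$, and $\mathcal K_p$ is the image of $\mathrm{Spin}(L_p)$.

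**Lemma 2.2.** *Let $p$ be odd and let $M$ be a unimodular $\mathbb Z_p$-lattice.*

(a) *If $\operatorname{rank}M\ge3$, then $M$ primitively represents every element of $\mathbb Z_p$.*

(b) *If $\operatorname{rank}M\ge4$, $x\in M$ is primitive, and $y\in M$ has unit norm, then $\langle\mathrm{Spin}(M)x,y\rangle=\mathbb Z_p$.*

*Proof.* (a) $M$ contains a hyperbolic plane.

(b) Let $m\in\mathbb Z_p$. Applying (a) to $y^\perp$ gives a primitive $x'$ with $Q(x')=Q(x)$ and $\langle x',y\rangle=m$. Witt's theorem over $\mathbb Z_p$ gives $g\in O(M)$ with $gx=x'$. The vector $x$ lies in a unimodular sublattice of rank at most $2$. Its orthogonal complement has rank at least $2$, so it has isometries with either determinant and any unit spinor norm. Multiplying $g$ by one of these, we can lift it to $\mathrm{Spin}(M)$. ∎

For $y\in\mathscr P$, the bends in the orbit of $y$ form the set $\langle\Gamma b,y\rangle$. Its closure in $\widehat{\mathbb Z}$ is
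$$\prod_p\langle\mathcal K_pb,y\rangle.\tag{2}$$
The map $k\mapsto\langle kb,y\rangle$ is a submersion, because $kb$ and $y$ are linearly independent. So each factor in (2) is compact and open. It equals $\mathbb Z_p$ for $p\notin\Sigma_0$, by Lemma 2.2. Hence the admissible integers form a finite union of residue classes.

**Lemma 2.3.** *Let $y\in\mathscr P$ and $\nu_p\in\langle\mathcal K_pb,y\rangle$. Let $z_1,\dots,z_k\in V$ not be multiples of $y$. Then there is $x\in\mathcal K_pb$ with $\langle x,y\rangle=\nu_p$ such that all $\langle x,z_j\rangle$ avoid any prescribed finite set.*

*Proof.* Start with any solution $x$. It is null, so it is not a multiple of $y$. As $y^\perp$ is an irreducible representation of $SO(y^\perp)$, each function $g\mapsto\langle gx,z_j\rangle$ is nonconstant on this connected group. The subgroup $\mathcal K_p\cap SO(y^\perp)$ is Zariski dense in it. ∎

## 3. Varieties with toral stabilizers

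Let $r\in\{1,2\}$, and let $B_1,\dots,B_r$ be definite quaternion algebras over $\mathbb Q$, non-isomorphic if $r=2$. Let $E_i$ be a sequence of quadratic fields with $|\operatorname{disc}E_i|\to\infty$, each embedded in every $B_j$.

We use the following result. For $r=1$ it is Duke's theorem [Du] in the adelic form of [ELMV, Theorem 4.6]. For $r=2$ it is [ALMW, Theorem 8.4], which rests on the joinings theorem of Einsiedler and Lindenstrauss [EL].

**Theorem 3.1.** *Let $\bar G=\prod_j PB_j^\times$, let $\bar T_i\subset\bar G$ be the diagonally embedded torus $E_i^\times/\mathbb G_m$, and let $g_i\in\bar G(\mathbb A)$. If $r=2$, assume that two fixed odd primes split in every $E_i$. Then every weak-∗ limit of the Haar probability measures on the orbits $\bar G(\mathbb Q)\bar T_i(\mathbb A)g_i$ is invariant under the image of $\prod_jB_j^1(\mathbb A)$.*

The sources assume only that the discriminants of the orbits tend to infinity. Those discriminants are $\gg|\operatorname{disc}E_i|$.

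Congruence conditions in a spin group force us to work with
$$G=\{(g_j)\in\textstyle\prod_j B_j^\times:\text{ all }\mathrm{Nrd}(g_j)\text{ are equal}\}/\mathbb G_m .$$
This is $\bar G$ if $r=1$, and a double cover of $\bar G$ if $r=2$. Let $T_i=E_i^\times/\mathbb G_m\subset G$. Fix a compact open subgroup $U=\prod U_p$ of $G(\mathbb A_f)$.

**Proposition 3.2.** *Let $\mathcal X_i$ be $G$-varieties over $\mathbb Q$, and let $\Omega_{i,p}\subset\mathcal X_i(\mathbb Q_p)$ be nonempty $U_p$-invariant sets. Assume:*

(a) *$G(\mathbb Q_p)$ is transitive on $\mathcal X_i(\mathbb Q_p)$ for every $p$;*

(b) *there is $\xi_i\in\mathcal X_i(\mathbb Q)$ with stabilizer $T_i$, lying in $\Omega_{i,p}$ for almost all $p$;*

(c) *if $r=2$, then for two fixed odd primes $p$, the set $\Omega_{i,p}$ contains a point whose stabilizer is a split torus independent of $i$.*

*Then for all large $i$, some point of $\mathcal X_i(\mathbb Q)$ lies in $\Omega_{i,p}$ for every $p$.*

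*Proof.* Choose $g_i\in G(\mathbb A_f)$ with $g_i^{-1}\xi_i\in\prod_p\Omega_{i,p}$, using the points in (c) at the two special primes. Let $\mu_i$ be the Haar probability measure on the orbit $G(\mathbb Q)T_i(\mathbb A_f)g_i$ in the compact space $[G]=G(\mathbb Q)\backslash G(\mathbb A_f)$.

Suppose $\gamma tg_i=u$ with $\gamma\in G(\mathbb Q)$, $t\in T_i(\mathbb A_f)$ and $u\in U$. Then $\gamma\xi_i=ug_i^{-1}\xi_i$ is the required point. So it suffices to prove $\mu(f)>0$, where $f$ is the indicator function of $G(\mathbb Q)U$ and $\mu$ is any limit of the $\mu_i$.

Let $G^+$ be the image of $\prod B_j^1(\mathbb A_f)$. Every positive rational is a reduced norm from each $B_j$. Hence the common reduced norm defines a map
$$\mathrm{nr}:[G]\to\mathbb A_f^\times/\mathbb Q_{>0}\mathbb A_f^{\times2}$$
whose fibres are the $G^+$-orbits. By class field theory, the only nontrivial character of the target that kills $\mathrm{nr}(T_i(\mathbb A_f))$ is the quadratic character of $E_i$. These characters leave every finite set, so $\mathrm{nr}_*\mu$ is Haar measure.

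Let $f^+$ be the average of $f$ over the fibres of nr. It is nonnegative, nonzero and $U$-invariant, so $\mu(f^+)>0$. It remains to prove $\mu(f)=\mu(f^+)$. For $r=1$ this follows from Theorem 3.1.

For $r=2$ we use Furstenberg's argument for compact group extensions. The kernel of $G(\mathbb A_f)\to\bar G(\mathbb A_f)$ is the compact central subgroup $Z=\prod_p\{(1,\pm1)\}$. The map $[G]/Z\to[\bar G]$ is injective, because a rational number that is a square in every $\mathbb Q_p$ is a square. So Theorem 3.1 shows that the $Z$-average $\mu^Z$ of $\mu$ is $G^+$-invariant.

Let $p$ be one of the primes in (c). Then $\mu$ is invariant under the split torus in (c). That torus contains the image $a$ of an element of $B_1^1(\mathbb Q_p)\times B_2^1(\mathbb Q_p)\cong SL_2(\mathbb Q_p)^2$ with eigenvalues $p^{\pm1}$ in both factors. By Mautner's lemma and strong approximation, $a$ acts ergodically on each fibre of nr. Therefore the Birkhoff averages $f_k$ of $f$ along $a$ converge to $f^+$ in $L^1(\mu^Z)$.

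All $f_k$, and $f^+$, are invariant under $Z\cap U$. Hence
$$|\mu(f)-\mu(f^+)|\le\mu(|f_k-f^+|)\le[Z:Z\cap U]\;\mu^Z(|f_k-f^+|)\longrightarrow0.\qquad∎$$

## 4. Proof of Theorem A

Suppose that $N_i\to+\infty$ are admissible integers that are not bends. Pass to a subsequence so that all $N_i$ lie in the set (2) for a single orbit $\Gamma v$, and $N_i\to\nu=(\nu_p)$ in $\widehat{\mathbb Z}$. Then
$$\nu_p\in\langle\mathcal K_pb,y\rangle\quad\text{for all }p\text{ and all }y\in\Gamma v.$$
Every number $\langle x,y\rangle$ with $x\in\Gamma b$ and $y\in\Gamma v$ is a bend. We will show that some $N_i$ has this form.

**Lemma 4.1.** *Let $\mathcal D$ be a family of squarefree rational polynomials having infinitely many roots altogether. Then, for some $D\in\mathcal D$, the discriminants of the fields $\mathbb Q(\sqrt{D(N_i)})$ are unbounded.*

*Proof.* Take finitely many members having at least five roots altogether. In a random subproduct, each of these roots has odd multiplicity with probability $1/2$. So some subproduct has a squarefree part $P$ of degree at least $3$. If the lemma failed, the numbers $P(N_i)$ would lie in finitely many square classes. This contradicts Siegel's finiteness theorem for integral points on the curves $ky^2=P(x)$ [Si]. ∎

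### 4.1. Cases 1 and 2

For a null vector $e$ and $t\perp e$, define the unipotent isometry
$$u_e(t)y=y+\langle y,e\rangle t-\langle y,t\rangle e-\tfrac12Q(t)\langle y,e\rangle e.$$
It is additive in $t$.

**Step 0: two unipotent subgroups.** We claim there is a rational subspace
$$W=(\mathbb Qe+\mathbb Qe')\perp\mathbb Qt_1\perp\dots\perp\mathbb Qt_k,\qquad k\ge3,$$
equal either to $V$ or to $w^\perp$ for some $w\in\mathscr P$, such that $e,e'$ are null and all $u_e(t_j),u_{e'}(t_j)$ lie in $\Gamma$.

In case 1, take $W=w^\perp$. It is indefinite of dimension at least $5$, hence isotropic by Meyer's theorem, so it has such a decomposition. Since $\Gamma_w$ has finite index in $O(L)_w$, it suffices to replace the $t_j$ by suitable multiples.

In case 2, take $W=V$. By Bieberbach's theorem, $\Gamma$ contains a full lattice of translations $u_e(t)$. We may take $e$ rational, since it spans the image of $(u_e(t)-1)^2$. Choose $e'\in\Gamma e$ independent of $e$. The translation lattices at $e$ and $e'$ are both rational lattices in $\{e,e'\}^\perp$. Choose the $t_j$ in their intersection. This proves the claim.

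Put $M=\mathbb Zt_1+\mathbb Zt_2+\mathbb Zt_3$. Fix $y\in\Gamma v$ with $\beta=\langle y,e\rangle\ne0$. For a null vector $x$, put $\alpha=\langle x,e\rangle$ and $\lambda=-\alpha\beta/2$, and let
$$f_x(t)=\langle x,u_e(t)y\rangle=\langle x,y\rangle+\langle\beta x-\alpha y,t\rangle+\lambda Q(t).$$
If $x\in\Gamma b$, then $f_x(M)$ consists of bends.

Choose a finite set $\Sigma\supset\Sigma_0$ such that, for $p\notin\Sigma$, the vectors $e,e',t_j$ lie in $L_p$ and the numbers $\beta,\langle e,e'\rangle,Q(t_j)$ are units.

**Step 1: primes in $\Sigma$.** For $p\in\Sigma$, Lemma 2.3 gives $x_p\in\mathcal K_pb$ with
$$\langle x_p,y\rangle=\nu_p,\qquad\langle x_p,e\rangle\ne0,\qquad\big\langle x_p,\beta t_1-\langle y,t_1\rangle e\big\rangle\ne0.$$
The last quantity is the derivative of $f_{x_p}(st_1)$ at $s=0$. By the implicit function theorem, $x_p$ has an open neighbourhood $O_p\subset\mathcal K_pb$ such that, for all $x\in O_p$, we have $\alpha\ne0$ and $f_x(M_p)$ contains a neighbourhood of $\nu_p$.

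**Step 2: the other primes.** Call $x\in\Gamma b$ *good* if $x\in O_p$ for all $p\in\Sigma$, and no prime outside $\Sigma$ divides both $\langle x,e\rangle$ and $\langle x,t_1\rangle$. We claim that good vectors are dense in $\prod_{p\in\Sigma}O_p$.

Any nonempty open subset contains some $x_0\in\Gamma b$ with $\langle x_0,t_1\rangle\ne0$. For $t'\in\mathbb Zt_2+\dots+\mathbb Zt_k$, put $x=u_{e'}(t')x_0\in\Gamma b$. Then $\langle x,t_1\rangle=\langle x_0,t_1\rangle$, while
$$\langle x,e\rangle=\langle x_0,e\rangle-\langle e,e'\rangle\big(\langle x_0,t'\rangle+\tfrac12Q(t')\langle x_0,e'\rangle\big).$$
Let $p\notin\Sigma$ be one of the finitely many primes dividing $\langle x_0,t_1\rangle$. If the displayed expression vanished modulo $p$ for all $t'$, then $x_0$ would be orthogonal modulo $p$ to $e,e',t_1,\dots,t_k$. So $x_0$ would be zero or a multiple of $w$ modulo $p$. This is impossible, since $x_0$ is primitive and null and $Q(w)=1$.

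By the Chinese remainder theorem, we can choose $t'$ so that $\langle x,e\rangle$ is a unit at all these primes and $t'$ is arbitrarily small at the primes in $\Sigma$. This proves the claim.

For good $x$ and $p\notin\Sigma$ we have $f_x(M_p)=\mathbb Z_p$. Indeed, if $p\nmid\alpha$, complete the square and use Lemma 2.2(a). If $p\mid\alpha$, then $f_x(st_1)$ is a nonconstant linear polynomial modulo $p$, and Hensel's lemma applies.

**Step 3: a global solution.** For good $x$, write
$$f_x(t)=\lambda Q(t-t_0)+c(x)\qquad(t\in M_{\mathbb Q}),$$
with $t_0\in M_{\mathbb Q}$. Since $\lambda\ne0$ and bends are bounded below, $\lambda>0$.

The function $c$ is a rational function on the null cone, homogeneous of degree one. It equals $1/2$ at the null vector $y-e/(2\beta)$, so it is nonconstant. Good vectors are Zariski dense in the cone by Step 2, so $c$ takes infinitely many values on them.

By Lemma 4.1 we can fix a good $x$, and pass to a subsequence, so that the fields
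$$E_i=\mathbb Q(\sqrt{-m_i\det M}),\qquad m_i=(N_i-c(x))/\lambda>0,$$
have discriminants tending to infinity in absolute value.

Apply Proposition 3.2 with $r=1$ and
$$G=SO(M_{\mathbb Q}),\qquad \mathcal X_i=\{z\in M_{\mathbb Q}:Q(z)=m_i\},\qquad\Omega_{i,p}=\mathcal X_i(\mathbb Q_p)\cap(M_p-t_0).$$
Take for $U_p$ the stabilizer of $M_p-t_0$. For large $i$, every $\Omega_{i,p}$ is nonempty by Steps 1 and 2. Witt's theorem gives (a). The Hasse–Minkowski theorem gives a rational point, and its stabilizer is the torus attached to $E_i$, so (b) holds.

Hence $N_i\in f_x(M)$ for large $i$. This is the required contradiction.

### 4.2. Case 3

Let $\Gamma_w$ be a congruence group. Put $W=w^\perp$, $\Delta=\det W<0$ and $H=\mathrm{Spin}(W)$. Then $\Gamma$ contains the image of $H(\mathbb Q)\cap\prod J_p$ for some compact open subgroup $\prod J_p$ of $H(\mathbb A_f)$. Enlarge $\Sigma_0$ so that, for $p\notin\Sigma_0$, the number $\Delta$ is a unit and $J_p=\mathrm{Spin}(L_p\cap W_p)$.

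Choose a prime $\ell\notin\Sigma_0$ modulo which $\Delta$ is not a square. By Lemma 2.2(b) and the density of $\Gamma$, we can fix $y\in\Gamma v$ with
$$\beta=\langle y,w\rangle\equiv1+\ell\pmod{\ell^2}.$$
Then $\operatorname{ord}_\ell(1-\beta^2)=1$. In particular $\beta\ne\pm1$, so $\beta<-1$.

For a null vector $x$, put $\alpha=\langle x,w\rangle$. The projections $\bar x=x-\alpha w$ and $\bar y=y-\beta w$ to $W$ satisfy
$$Q(\bar x)=-\alpha^2,\qquad Q(\bar y)=1-\beta^2,\qquad\langle x,hy\rangle=\alpha\beta+\langle\bar x,h\bar y\rangle\quad(h\in H).$$
If $\langle x,hy\rangle=N$, the Gram determinant of $\bar x,h\bar y$ is $-D_x(N)$, where
$$D_x(N)=N^2-2\alpha\beta N+\alpha^2.$$
We will use the following observation twice.

(∗) *Suppose $\langle x,hy\rangle=N$ and $D_x(N)\ne0$. Let $P$ be the plane spanned by $\bar x$ and $h\bar y$. Then the function $s\mapsto\langle x,shy\rangle$ on the torus $\mathrm{Spin}(P)$ has nonzero derivative at $s=1$.*

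Indeed, the Lie algebra is spanned by $z\mapsto\langle z,h\bar y\rangle\bar x-\langle z,\bar x\rangle h\bar y$, and the derivative in this direction is the Gram determinant.

**Step 1: the choice of $x$.** Let $\Sigma$ consist of $\Sigma_0$ and the primes at which $1-\beta^2$ is not a unit. For $p\in\Sigma$, Lemma 2.3 gives $x_p\in\mathcal K_pb$ with $\langle x_p,y\rangle=\nu_p$, $\alpha\ne0$ and $D_{x_p}(\nu_p)\ne0$. By (∗), $x_p$ has an open neighbourhood $O_p\subset\mathcal K_pb$ such that, for $x\in O_p$, we have $\alpha\neq0$ and $\langle x,J_py\rangle$ contains a neighbourhood of $\nu_p$.

Choose two primes $p_1,p_2\notin\Sigma$ modulo which $\Delta$ is a square. For $p=p_1,p_2$, let $O_p$ be the set of $x\in\mathcal K_pb$ for which exactly one of $\alpha,\nu_p$ is a unit. This open set is nonempty by Lemma 2.2(b). On it, $\Delta D_x(\nu_p)$ is the square of a unit.

The vectors $x\in\Gamma b$ lying in all these $O_p$ give infinitely many values of $\alpha$. The roots of $D_x$ are $\alpha(\beta\pm\sqrt{\beta^2-1})$. So by Lemma 4.1 we can fix such an $x$, and pass to a subsequence, so that
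$$E_i=\mathbb Q\big(\sqrt{\Delta D_x(N_i)}\big)$$
satisfies $|\operatorname{disc}E_i|\to\infty$. Put
$$\mathcal X_i=\{h\in H:\langle x,hy\rangle=N_i\},\qquad\Omega_{i,p}=\mathcal X_i(\mathbb Q_p)\cap J_p.$$

Let $p\notin\Sigma$. The vector $\bar x$ is primitive in $L_p\cap W_p$, because $x$ is not a multiple of $w$ modulo $p$. Also $Q(\bar y)$ is a unit. So $\langle x,J_py\rangle=\mathbb Z_p$ by Lemma 2.2(b). Thus, for large $i$, every $\Omega_{i,p}$ is nonempty.

**Step 2: two quaternion algebras.** The orthogonal complements of $\bar x$ and $\bar y$ in $W$ are positive definite ternary spaces. Let $B_1,B_2$ be their even Clifford algebras. These are definite quaternion algebras. The groups $B_1^\times$ and $B_2^\times$ are the stabilizers of $\bar x$ and $\bar y$ in the even Clifford group $\mathrm{GSpin}(W)$, whose norm restricts to their reduced norms.

The two algebras are not isomorphic. Indeed, $W_\ell$ is the sum of a hyperbolic plane and the norm form $q_0$ of the unramified quadratic extension of $\mathbb Q_\ell$. The complement of a vector of norm $m\ne0$ is therefore $\langle-m\rangle\perp q_0$, which is isotropic exactly when $\operatorname{ord}_\ell m$ is even. So $B_1$ splits at $\ell$ and $B_2$ does not.

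The group $G$ of §3 acts on $H$ by $h\mapsto g_1hg_2^{-1}$ and preserves each $\mathcal X_i$. Choose $U$ small enough to preserve $\prod J_p$.

**Step 3: the hypotheses of Proposition 3.2.** We take $i$ large.

(a) Let $h,h'\in\mathcal X_i(\mathbb Q_p)$. The vectors $h\bar y$ and $h'\bar y$ have the same component along $\bar x$. Their components orthogonal to $\bar x$ both have norm $D_x(N_i)/\alpha^2\ne0$. By Witt's theorem there is $g_1\in B_1^\times(\mathbb Q_p)$ carrying $h\bar y$ to $h'\bar y$. Then $g_2=h'^{-1}g_1h$ fixes $\bar y$ and has the same norm as $g_1$. Thus $h'=g_1hg_2^{-1}$ with $(g_1,g_2)\in G(\mathbb Q_p)$.

(b) The positive number $D_x(N_i)/\alpha^2$ is represented by $W\cap\bar x^\perp$ over every completion, hence over $\mathbb Q$. So there is $\sigma\in SO(W)(\mathbb Q)$ with $\langle\bar x,\sigma\bar y\rangle=N_i-\alpha\beta>0$.

For $h\in H(\mathbb Q)\cap\prod J_p$, the numbers $\langle\bar x,h\bar y\rangle$ have constant sign and are unbounded. They are bounded below, because bends are. Hence $\langle\bar x,\bar y\rangle>0$. So $\sigma$ preserves the time orientation and has positive spinor norm. Multiplying a lift of $\sigma$ on the right by an element of $B_2^\times$ of the inverse norm gives a point $h\in\mathcal X_i(\mathbb Q)$. It lies in $J_p$ for almost all $p$.

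Let $P$ be the span of $\bar x$ and $h\bar y$. The stabilizer of $h$ in $G$ is
$$\{(t,h^{-1}th):t\in C^0(W\cap P^\perp)^\times\}/\mathbb G_m,\tag{3}$$
where $C^0$ denotes the even Clifford algebra. Since $\det P=-D_x(N_i)$, this algebra is $E_i$.

(c) Let $p=p_1$ or $p_2$. Choose $h_0\in J_p$ with $\langle x,h_0y\rangle=\nu_p$, and let $P$ be the span of $\bar x$ and $h_0\bar y$. By (∗), there are $s_i\to1$ in $\mathrm{Spin}(P)(\mathbb Q_p)$ with $s_ih_0\in\Omega_{i,p}$. Each $s_i$ preserves $P$ and commutes with $C^0(W_p\cap P^\perp)$. By (3), the stabilizer of $s_ih_0$ is independent of $i$. It is split because $\Delta D_x(\nu_p)$ is a square.

Proposition 3.2 now gives $h\in H(\mathbb Q)\cap\prod J_p$ with $\langle x,hy\rangle=N_i$. So $N_i$ is a bend. This contradiction completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

The dimension $\delta$ equals the critical exponent of $\Gamma$ [Su]. A sphere stabilizer is a divergent subgroup with exponent $n-1$ and a smaller limit set. Hence $\delta>n-1$ by [DOP, Proposition 2]. In particular $\delta>(n+5)/2$ when $n\ge7$.

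Fix an orbit $\Gamma v\subset\mathscr P$. Fix a smooth $\psi\ge0$ supported in $[1/2,2]$ with $\psi(1)=1$. Write $\mathbf e(t)=\exp(2\pi it)$ and $X=\sqrt N$, and put
$$S(\theta)=\sum_{y\in\Gamma v}\psi\Big(\frac{\langle b,y\rangle}N\Big)\,\mathbf e\big(\theta\langle b,y\rangle\big).$$
The main estimate is the following. A star denotes summation over reduced residues.

**Proposition 5.1.** *For large $N$ and $q(1+|\kappa|)\le2X$,*
$$\sum_{a\bmod q}^{*}\Big|S\Big(\frac aq+\frac\kappa N\Big)\Big|\ll_\varepsilon N^\delta q^{1/2+\varepsilon}\big(q(1+|\kappa|)\big)^{d/2-\delta}.$$

### 5.1. Counting close congruent pairs

For $z\in\mathbb H$, the formula $\|x\|_z^2=Q(x)+2\langle x,z\rangle^2$ defines a Euclidean norm on $V_{\mathbb R}$. It satisfies $\|x\|_{z'}\le\exp(\operatorname{dist}(z,z'))\|x\|_z$.

Let $C$ be the convex hull of $\Lambda$, and let $C_R$ be its $R$-neighbourhood. The set $C_R$ is convex and $\Gamma\backslash C_R$ has finite volume. Since $\mathscr P$ is bounded, $C_R$ is bounded in the Euclidean metric. Implied constants may depend on $R$.

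The point $\infty$ lies in the domain of discontinuity, so its stabilizer in $\Gamma$ is trivial. Fix $z_0\in C$ and define $\Pi_{\gamma b}=\{\gamma z_0\}$. Let $\mathcal O$ be either $\Gamma b$ or $\Gamma v$. For $x\in\mathcal O$ we have $\Pi_x\subset C$ and
$$\|x\|_z\asymp\exp(\operatorname{dist}(z,\Pi_x))\qquad(z\in C_R).\tag{4}$$
For spheres this follows from $|\langle x,z\rangle|=\sinh\operatorname{dist}(z,\Pi_x)$. For $x=b$, both sides are comparable to $1/h$ on $C_R$.

Call $x,x'\in\mathcal O$ *congruent* if $x-x'$ lies in $qL^*$ (when $\mathcal O=\Gamma b$) or in $qL$ (when $\mathcal O=\Gamma v$). Distinct elements of $\mathcal O$ satisfy $Q(x-x')>0$. By rationality, distinct congruent elements therefore satisfy
$$\|x-x'\|_z^2\ge Q(x-x')\gg q^2\qquad\text{for all }z\in\mathbb H.\tag{5}$$

Let $F_Y(z)$ be the vector, indexed by the congruence classes, that counts the $x\in\mathcal O$ in each class with $\|x\|_z\le Y$. Its $\ell^1$ and $\ell^2$ norms are $\Gamma$-invariant functions of $z$.

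**Lemma 5.2.** *For $Y\ge1$,*
$$\int_{\Gamma\backslash C_R}|F_Y|_1\ll Y^\delta,\qquad\int_{\Gamma\backslash C_R}|F_Y|_2^2\ll Y^\delta+Y^{2\delta}q^{-\delta}.$$

*Proof.* Let $A_\rho$ be the operator of integration over balls of radius $\rho\ge1$. The Patterson–Sullivan construction gives a positive $\Gamma$-invariant Laplace eigenfunction $\phi$ with eigenvalue $\delta(n-\delta)$. Since $\delta>n/2$, the corresponding spherical function is $\ll\exp((\delta-n)t)$ at radius $t$. So $A_\rho\phi\ll\exp(\delta\rho)\phi$. By Schur's test, $A_\rho$ has norm $\ll\exp(\delta\rho)$ on $L^2(\Gamma\backslash\mathbb H)$.

Let $1\le Y_0\le Y$, $z\in C_R$ and $\|x\|_z\le Y$. Move from $z$ towards $\Pi_x$ by the distance $\log(Y/Y_0)$, stopping if $\Pi_x$ is reached. We stay in $C_R$. By (4), the norm of $x$ is at most $cY_0$ throughout the unit ball about the endpoint, for a constant $c\ge1$. Hence, on $C_R$ and in each coordinate,
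$$F_Y\ll A_{1+\log(Y/Y_0)}\big(1_{C_{R+1}}F_{cY_0}\big).$$
Minkowski's inequality and the operator bound give
$$\int_{\Gamma\backslash C_R}|F_Y|_2^2\ll(Y/Y_0)^{2\delta}\int_{\Gamma\backslash C_{R+1}}|F_{cY_0}|_2^2.\tag{6}$$

Take $q=Y_0=1$. Then $F_c$ is bounded by (5), so the left side of (6) is $\ll Y^{2\delta}$. Cauchy–Schwarz gives the first assertion, which does not depend on $q$.

If $Y\le cq$, every coordinate of $F_Y$ is bounded by (5). So $|F_Y|_2^2\ll|F_Y|_1$, and the integral is $\ll Y^\delta$. For larger $Y$, apply (6) with $Y_0=q$. ∎

**Lemma 5.3.** *Let $Y,K\ge1$. Let $\mathcal E_{\mathcal O}(z)$ be the number of congruent pairs $(x,x')\in\mathcal O^2$ with*
$$\|x\|_z\le Y,\qquad\|x'\|_z\le Y,\qquad\|x-x'\|_z\le Y/K.$$
*Then $\int_{\Gamma\backslash C_R}\mathcal E_{\mathcal O}\ll Y^\delta+Y^{2\delta}(qK)^{-\delta}$.*

*Proof.* The pairs with $x=x'$ contribute $\ll Y^\delta$ by Lemma 5.2. For $x\ne x'$, put $u=x-x'$, $s=x+x'$ and $\tau=\sqrt{Q(u)}$. Then $u\perp s$. By (5), only pairs with $q\ll\tau\le Y/K$ occur.

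Let $\mathcal R\subset\mathbb H$ be the set where the pair is counted. For suitable constants $c,R'$, let
$$\mathcal R'=\{z\in C_{R'}:\|x\|_z\le c\tau,\ \|x'\|_z\le c\tau\}.$$
With $\Gamma_{x,x'}$ the stabilizer of the ordered pair, we claim that
$$\operatorname{vol}(\Gamma_{x,x'}\backslash\mathcal R)\ll(Y/\tau)^nK^{-1}\operatorname{vol}(\Gamma_{x,x'}\backslash\mathcal R').\tag{7}$$

*Suppose first that $x,x'$ are not tangent spheres.* Then $-Q(s)=\tau^2-4Q(x)$ is positive and has bounded denominator, so it is $\asymp\tau^2$. The stabilizer fixes the timelike vector $s$ and is therefore trivial.

Use Lorentz-orthonormal coordinates $(\zeta_0,\zeta_1,\zeta')\in\mathbb R\times\mathbb R\times\mathbb R^n$ whose first two axes are along $s$ and $u$. The volume element of $\mathbb H$ is $d\zeta_1\,d\zeta'/\zeta_0$. On $\mathcal R$ we have $|\zeta'|\le\zeta_0\ll Y/\tau$ and $|\zeta_1|\le Y/(K\tau)$. Hence $\operatorname{vol}\mathcal R\ll(Y/\tau)^n/K$.

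Next, $\exp(\operatorname{dist}(\Pi_x,\Pi_{x'}))\ll\tau^2$. For spheres this holds because $\tau^2=2+2\cosh\operatorname{dist}(\Pi_x,\Pi_{x'})$. For a pair $(b,\gamma b)$, the points $\gamma\infty$ with $\gamma\ne1$ stay away from $\infty$. So $\tau^2=2|\langle b,\gamma b\rangle|\gg\|\gamma b\|_{z_0}$, and (4) applies.

By (4) again, $\mathcal R'$ contains the unit ball about the midpoint of the shortest segment from $\Pi_x$ to $\Pi_{x'}$. This proves (7) in the first case.

*Suppose now that $x,x'$ are tangent spheres*, so $\tau=2$. Use a half-space model in which the two balls are $\{\pm\xi_1\ge1\}$. Then
$$\mathcal R\subset\{h\ge1/Y,\ |\xi_1|\le hY/K\},\qquad\mathcal R'\supset\{1\le h\le2,\ |\xi_1|\le1\}.$$
The stabilizer fixes $h$ and $\xi_1$, and acts isometrically on the other $n-1$ coordinates. So (7) follows from $\int_{1/Y}^\infty(hY/K)h^{-n-1}dh\ll Y^n/K$.

Sum (7) over the $\Gamma$-orbits of congruent pairs with $t\le\tau<2t$, where $t\gg q$. By unfolding and Lemma 5.2, these pairs contribute
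$$\ll(Y/t)^nK^{-1}\int_{\Gamma\backslash C_{R'}}|F_{2ct}|_2^2\ll Y^nK^{-1}t^{2\delta-n}q^{-\delta}.$$
Summing over dyadic $t\le Y/K$ gives $\ll Y^{2\delta}q^{-\delta}K^{n-1-2\delta}$. This suffices because $\delta>n-1$. ∎

### 5.2. Proof of Proposition 5.1

We need a form of the double large sieve of Bombieri and Iwaniec [BI]. Let $K\ge1$ be an integer. A *cell* in $\mathbb R^d\times(\mathbb Z/q)^d$ is the product of a cube $(m+[0,1)^d)/K$, $m\in\mathbb Z^d$, with a point.

**Lemma 5.4.** *Let $(u_i,x_i)$ and $(u'_j,y_j)$ be finite families in $\mathbb R^d\times(\mathbb Z/q)^d$ with $u_i,u'_j=O(1)$. Let $E$ and $E'$ be the numbers of ordered pairs, in the first and second family respectively, that share a cell. For coefficients $\alpha_i,\beta_j=O(1)$,*
$$\Big|\sum_{i,j}\alpha_i\beta_j\,\mathbf e\big(Ku_i\cdot u'_j+x_i\cdot y_j/q\big)\Big|^2\ll(qK)^dEE'.$$

*Proof.* Write $u=(m+\epsilon)/K$ and $u'=(m'+\epsilon')/K$ with $\epsilon,\epsilon'\in[0,1)^d$. Then
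$$Ku\cdot u'=m\cdot m'/K+\epsilon\cdot u'+(m/K)\cdot\epsilon'.$$
The last two terms pair bounded vectors depending on $i$ with bounded vectors depending on $j$. Expanding their exponential in a power series separates the variables at bounded cost.

What remains is a bilinear form in the sums over cells, with matrix $\mathbf e(m\cdot m'/K+x\cdot y/q)$. Since $m,m'=O(K)$, this matrix consists of $O(1)$ finite Fourier matrices, each of norm $(qK)^{d/2}$. ∎

We now write $S(\theta)$ exactly as an integral of bilinear forms. Fix a smooth $f\ge0$, supported in $[1/10,10]$ and positive on $[1/4,4]$. For $x\in\Gamma b$ and $y\in\Gamma v$, put
$$\omega_z(x,y)=f(\langle x,z\rangle/X)\,f(-\langle y,z\rangle/X).$$
Suppose $\langle x,y\rangle=sN$ with $s\in[1/2,2]$. Move $x$ to $b$, use (1), and rescale the half-space by $X$. This gives
$$\int_{\mathbb H}\omega_z(x,y)\,dz=I_N(s):=\int f\Big(\frac1h\Big)f\Big(\frac{s(|\xi|^2+h^2)}{2h}-\frac1{2shN}\Big)\frac{d\xi\,dh}{h^{n+1}}.$$
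As $N\to\infty$, $I_N$ converges with all derivatives to a positive function on $[1/2,2]$. So the functions $\Psi_N=\psi/I_N$ have uniformly rapidly decaying Fourier transforms.

Before rescaling, a point $z$ in the support of the integrand has height $\asymp1/X$ and lies at horizontal distance $O(1/X)$ from the sphere $y$, which is contained in $\Lambda$. Hence $z\in C_R$ for a fixed $R$. Since $b$ has trivial stabilizer, unfolding gives
$$S(\theta)=\int_{\Gamma\backslash C_R}\sum_{x\in\Gamma b}\sum_{y\in\Gamma v}\omega_z(x,y)\,\Psi_N\Big(\frac{\langle x,y\rangle}N\Big)\mathbf e\big(\theta\langle x,y\rangle\big)\,dz.$$
Put $\mathcal B_z(\theta)=\sum_{x,y}\omega_z(x,y)\,\mathbf e(\theta\langle x,y\rangle)$. By Fourier inversion,
$$S(\theta)=\int_{\mathbb R}\widehat\Psi_N(\eta)\int_{\Gamma\backslash C_R}\mathcal B_z(\theta+\eta/N)\,dz\,d\eta.\tag{8}$$

Fix $z$ and any real $\kappa$, and put $K=1+\lfloor|\kappa|\rfloor$. There are linear isometries $\iota,\iota'$ from $(V_{\mathbb R},\|\cdot\|_z)$ to $\mathbb R^d$ with $\langle x,y\rangle=\iota x\cdot\iota'y$. The pairing between $L^*/qL^*$ and $L/qL$ is perfect.

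To bound $\sum_a^*|\mathcal B_z(a/q+\kappa/N)|$, remove the absolute values by inserting coefficients of modulus one. Then apply Lemma 5.4 to the families
$$\big(\iota x/X,\ x\bmod q\big)\qquad\text{and}\qquad\big(\kappa\,\iota'y/(KX),\ ay\bmod q\big).$$
The second family is indexed by pairs $(a,y)$. Only vectors of norm $O(X)$ occur.

Take $Y$ in Lemma 5.3 to be a large constant multiple of $X$. Then $E\le\mathcal E_{\Gamma b}(z)$. For each fixed $(a,a')$, the number of pairs $(y,y')$ counted by $E'$ is at most $\mathcal E_{\Gamma v}(z)$, by Cauchy–Schwarz.

Let $k\ge1$ be a fixed integer with $k\langle L,L\rangle\subset\mathbb Z$. Since $Q(y)=Q(y')=1$, the congruence $ay\equiv a'y'\bmod qL$ forces $ka^2\equiv ka'^2\bmod q$. This leaves $O(q^{1+\varepsilon})$ pairs $(a,a')$. So $E'\ll q^{1+\varepsilon}\mathcal E_{\Gamma v}(z)$.

Cauchy–Schwarz in $z$ and Lemma 5.3 now give, for every real $\kappa$,
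$$\int_{\Gamma\backslash C_R}\sum_a^*\big|\mathcal B_z(a/q+\kappa/N)\big|\,dz\ll q^{1/2+\varepsilon}(qK)^{d/2}\big(X^\delta+X^{2\delta}(qK)^{-\delta}\big).$$
Replacing $\kappa$ by $\kappa+\eta$ changes $K$ by a factor $O(1+|\eta|)$ in either direction. By (8), the same bound therefore holds for $\sum_a^*|S(a/q+\kappa/N)|$. When $qK\le2X$, the first term in the bracket is bounded by a constant times the second. This proves Proposition 5.1. ∎

### 5.3. The main term

Let $\Gamma'\lhd\Gamma$ have finite index. Apart from the enclosing sphere, the spheres $y\in\Gamma'v$ correspond to the common perpendiculars in $\Gamma'\backslash\mathbb H$ between a high horoball $\{h\ge h_0\}$ and $\Pi_v$. The perpendicular attached to $y$ has length $\log(h_0\langle b,y\rangle)$.

By [PP, Theorem 1], the number of perpendiculars of length at most $t$ is asymptotic to
$$\frac{\|\sigma_b\|\,\|\sigma_v\|}{\delta\,\|m_{BM}\|}\exp(\delta t).$$
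Here $m_{BM}$ is the Bowen–Margulis measure, which is finite and mixing for geometrically finite groups. The skinning measures $\sigma_b,\sigma_v$ are nonzero, and they are finite because $\delta>1$ [OS, Theorem 1.5].

Passing from $\Gamma$ to $\Gamma'$ multiplies $\|\sigma_b\|$, $\|\sigma_v\|$ and $\|m_{BM}\|$ by $1$, $[\Gamma_v:\Gamma'_v]$ and $[\Gamma:\Gamma']$ respectively. So all $\Gamma'$-orbits in $\Gamma v$ have the same asymptotic constant.

Take for $\Gamma'$ the kernel of the action on $L/qL$. We find that the spheres in $\Gamma v$ of bend at most $T$ number $(c_v+o(1))T^\delta$, with $c_v>0$. Moreover, their bends equidistribute in $\widehat{\mathbb Z}$ according to $\mu_v$, the image of Haar measure on $\prod\mathcal K_p$ under $k\mapsto\langle b,kv\rangle$. Hence, for fixed $a,q,\kappa$,
$$N^{-\delta}S\Big(\frac aq+\frac\kappa N\Big)\longrightarrow c_v\,\widehat\mu_v(a/q)\int\psi(s)\,\mathbf e(\kappa s)\,\delta s^{\delta-1}ds,\tag{9}$$
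where $\widehat\mu_v(a/q)=\int\mathbf e(am/q)\,d\mu_v(m)$.

Our hypothesis says that $\delta-d/2>3/2$. So for small $\varepsilon$, the bound of Proposition 5.1, divided by $N^\delta$, is summable in $q$ and integrable in $\kappa$. Together with (9) at $\kappa=0$, this shows that
$$\mathfrak S_v(m)=\sum_{q\ge1}\sum_{a\bmod q}^*\widehat\mu_v(a/q)\,\mathbf e(-am/q)$$
converges absolutely. It is therefore a continuous density for $\mu_v$ on $\widehat{\mathbb Z}$.

The number of spheres of bend $N$ in $\Gamma v$ is $\int_0^1S(\theta)\mathbf e(-N\theta)\,d\theta$. Use the Farey dissection of order $\lfloor X\rfloor$, and write $\theta=a/q+\kappa/N$. The arc about $a/q$ contains the range $|\kappa|\le X/(2q)$ and is contained in $|\kappa|\le X/q$. So Proposition 5.1 applies on every arc.

Apply dominated convergence to the difference between the two sides of (9), and then Fourier inversion in $\kappa$. We obtain
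$$\#\{y\in\Gamma v:\langle b,y\rangle=N\}=\big(c_v\delta\,\mathfrak S_v(N)+o(1)\big)N^{\delta-1}.$$
Summing over the finitely many orbits gives the asymptotic formula with $\mathfrak S=\delta\sum_vc_v\mathfrak S_v$. By continuity, this function is bounded and equals the limit stated in Theorem B.

Finally, $\mu_v$ is a product measure. So $\mathfrak S_v=\prod_p\mathfrak S_{v,p}$ is the product of the local densities, and absolute convergence gives $\sum_p\sup|\mathfrak S_{v,p}-1|<\infty$. Each local measure is the image of Haar measure under a submersion, so $\mathfrak S_{v,p}$ is positive on $\langle b,\mathcal K_pv\rangle$. Thus $\mathfrak S_v$ is positive, and hence bounded below, on the compact set (2). Every admissible integer lies in one of these sets. This proves Theorem B. ∎
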